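\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,url}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Norm}{Norm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}

\begin{document}

\title{A quadratic bound for the Lenstra constant of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field of degree $n$. Its Lenstra constant $M(K)$ is the
largest size of a set of integers of $K$ whose pairwise differences are units.
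The classical upper bound for $M(K)$ is $2^n$. We prove that
$M(K)\leq 6n(n+3)$. More generally, in characteristic zero, a set whose
differences lie in a multiplicative group of rank $r$ has at most
$6(r+1)(r+4)$ elements. It follows, without the Riemann hypothesis, that
Lenstra's two explicit criteria for the Euclidean algorithm apply to only
finitely many fields. We also show that a finite orbit of a rational function
with good reduction outside $s$ places, the archimedean ones included, has
$O(s^2)$ elements. The implied constant is absolute.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $n$, with ring of integers $O_K$,
discriminant $D_K$ and signature $(r_1,r_2)$. Elements
$\omega_1,\dots,\omega_M$ of $O_K$ form an \emph{exceptional sequence} if
\begin{equation}\label{eq:exc}
\omega_i-\omega_j\in O_K^*\qquad\text{for all } i\neq j.
\end{equation}
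The greatest length of such a sequence is the \emph{Lenstra constant} $M(K)$.
We study how fast it can grow with $n$.

The $\omega_i$ are distinct modulo every proper ideal. Taking the ideal
$2O_K$ gives Lenstra's bound (\cite{Le})
\begin{equation}\label{eq:trivial}
M(K)\leq 2^n.
\end{equation}
For the cyclotomic field of prime conductor $p$, one has $M(K)=p=n+1$. Many
further examples are constructed in \cite{Le}, \cite{LM} and \cite{Me}, and
precise results on exceptional units in unit rank two were recently obtained
by Lu (\cite{Lu}). To my knowledge, it has remained open whether $M(K)$ can
grow exponentially with $n$. We shall see that it grows at most quadratically.

\subsection{Lenstra's criterion}
The constant $M(K)$ was introduced in order to construct Euclidean fields. Let
$\sigma_n$ be Rogers' upper bound for the density of sphere packings in
$\R^n$, and put
\begin{equation}\label{eq:alpha}
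\alpha_K=\min\left(\frac{n!}{n^n}\Bigl(\frac4\pi\Bigr)^{r_2},\
\sigma_n\,\Gamma\Bigl(1+\frac n2\Bigr)\Bigl(\frac{4}{\pi n}\Bigr)^{n/2}\right).
\end{equation}
Consider the condition

\smallskip
\textbf{(L)} : \quad $M(K)>\alpha_K\sqrt{|D_K|}$.
\smallskip

The two explicit criteria of \cite{Le} can be stated together as follows.

\begin{theorem}[Lenstra]\label{T:lenstra}
If $K$ satisfies \textbf{\textup{(L)}}, then $O_K$ is Euclidean for the norm.
\end{theorem}

Assuming the generalized Riemann hypothesis, Lenstra observed that
\eqref{eq:trivial} allows only finitely many fields to satisfy \textbf{(L)}.
The unconditional lower bounds for discriminants are too weak for that
argument.

\subsection{Unit equations}
An exceptional sequence beginning with $0,1$ provides $M-2$ solutions of the
equation $x+y=1$ in units. The theorems of Evertse (\cite{Ev}) and of Beukers
and Schlickewei (\cite{BS}) therefore bound $M$ exponentially in the rank.
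This remains so when $O_K^*$ is replaced by a group of $S$-units or by any
group of finite rank. Counting solutions cannot give a bound polynomial in the
rank: Erd\H os, Stewart and Tijdeman showed that the number of solutions can
be superpolynomial (\cite{EST}).

The same exponential dependence occurs in two related problems. The first is
that of the prime factors of the sums $a+b$, with $a$ and $b$ in two given
sets (\cite{ET}, \cite{GST}). The second is that of the length of finite
orbits of polynomials over $O_K$ (\cite{Na}, \cite{Pe}), or of rational
functions with good reduction outside a set $S$ of places (\cite{MS},
\cite{Ca}, \cite{CP}). For example, Pezda's bound for polynomial cycles in
$O_K$ is $2^{n+1}(2^n-1)$. The bounds of Morton and Silverman, of Canci, and
of Canci and Paladino do not depend on the degree of the function, but they
are at least exponential in $n$ or in $|S|$.

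\subsection{The method}
The only arithmetic fact we use is the product formula. At each place we move
the points by a homography so that they are balanced, and we form the matrix
of the negative logarithms of their distances. The product formula determines
the sum of these matrices off the diagonal. We then estimate the trace of the
sum from above and from below.

Several ingredients come from elsewhere. Positivity of logarithmic energies
underlies the inequality of Elkies, applied to torsion points in \cite{HS}.
Balancing by a homography is Hersch's device (\cite{He}). Cutting off a
self-energy at the distance to the nearest neighbour goes back to Onsager
(\cite{On}), and we decompose the kernel into balls as Fefferman and de la
Llave do (\cite{FL}). Deza's theorem on equidistant codes (\cite{De}) is a
combinatorial analogue of Proposition~\ref{P:main}.

I also recall the announcement in 2026 of a machine-generated proof of a
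square-root bound in the one-set problem of Erd\H os and Tur\'an over $\Z$
(\cite{EP}). I have not been able to consult it. As I remember it, it compares
nested $p$-adic partitions with a conditionally definite archimedean kernel
and uses a matching of neighbouring points. I claim no novelty for that
special case or for those ideas.

\bigskip
{\large\bf Part 1. Statement of the results}

\section{The Lenstra constant}

The rank of an abelian group $\Gamma$ is the dimension of $\Gamma\otimes\Q$.

\begin{theorem}\label{T:rank}
Let $F$ be a field of characteristic zero and $\Gamma$ a subgroup of $F^*$ of
finite rank $r$. Let $A$ be a subset of $F$ such that $a-a'\in\Gamma$ for all
distinct $a,a'\in A$. Then
$$|A|\leq 6(r+1)(r+4).$$
\end{theorem}

By Dirichlet's unit theorem, this contains the following statement.

\begin{theorem}\label{T:M}
For every number field $K$ of degree $n$ and signature $(r_1,r_2)$, we have
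$$M(K)\leq 6(r_1+r_2)(r_1+r_2+3)\leq 6n(n+3).$$
\end{theorem}

This improves on \eqref{eq:trivial} for every $n\geq 10$.

\begin{corollary}\label{C:L}
Up to isomorphism, only finitely many number fields satisfy
\textbf{\textup{(L)}}.
\end{corollary}

\section{Differences between two sets}

In this section and the next, $S$ is a finite set of places of $K$ containing
the archimedean ones, $s=|S|$, and $O_S$ is the ring of $S$-integers.

\begin{theorem}\label{T:two}
Let $A$ and $B$ be subsets of $K$ such that $a-b\in O_S^*$ for all $a\in A$
and $b\in B$. Then
$$\min(|A|,|B|)\leq 6s(s+3).$$
\end{theorem}

For instance, let $A$ and $B$ be two sets of $N$ positive integers, and let
$\omega$ be the number of primes dividing the product of the sums $a+b$. The
theorem, applied to $A$ and $-B$, gives $N\leq 6(\omega+1)(\omega+4)$.

\section{Finite orbits}

Let $\tau(m)$ denote the number of positive divisors of $m$.

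\begin{theorem}\label{T:orbit}
Assume that one of the following conditions holds:
\begin{itemize}
\item[1)] $f\in K(X)$ is nonconstant and has good reduction outside $S$, and
$P\in\PP^1(K)$.
\item[2)] $f\in O_S[X]$ and $P\in O_S$.
\end{itemize}
Suppose that the forward orbit of $P$ under $f$ is finite. Let $N$ be its
cardinality and $m$ the length of the cycle that it contains. Then
$$N\leq 6\bigl(s+\tau(m)\bigr)\bigl(s+\tau(m)+3\bigr).$$
In particular $N\leq 6s^2+O(s^{5/3})$, with an absolute implied constant.
\end{theorem}

Thus every finite orbit in $O_K$ of a polynomial of $O_K[X]$, monic or not
and of any degree, has $O(n^2)$ elements.

\section{Question}

I do not know whether the exponent $2$ is optimal. If $p$ is the $r$-th prime,
the set $\{0,1,\dots,p\}$ satisfies the hypothesis of Theorem~\ref{T:rank} for
a group of rank $r$, and its size is asymptotic to $r\log r$.

\begin{question}
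Can the bound of Theorem~\ref{T:rank} be replaced by $r^{1+o(1)}$?
\end{question}

This would be false in positive characteristic. The $q^2$ polynomials of
degree at most $1$ over $\F_q$ have their differences in a subgroup of
$\F_q(X)^*$ of rank $q$.

\bigskip
{\large\bf Part 2. The metric inequality}

\medskip
Throughout this part, $I$ is a finite set with $M\geq 3$ elements. A sum over
$i,j$ runs over all ordered pairs of elements of $I$, including those with
$i=j$.

\section{Distances on $I$}

We call \emph{distance} a symmetric function $d$ with positive values,
defined on the pairs of distinct elements of $I$, of one of the following two
types.
\begin{itemize}
\item[1)] \emph{Ultrametric}: $d(i,k)\leq\max\bigl(d(i,j),d(j,k)\bigr)$ for
all distinct $i,j,k$.
\item[2)] \emph{Archimedean}: $d(i,j)=|\det(\xi_i,\xi_j)|$, where the
$\xi_i\in\C^2$ are pairwise linearly independent.
\end{itemize}
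For distinct complex numbers $z_i$, the function $|z_i-z_j|$ is an archimedean
distance, with $\xi_i=(z_i,1)$.

\begin{proposition}\label{P:main}
Let $d_1,\dots,d_s$ be distances on $I$, at least one of which is archimedean.
Let $w_1,\dots,w_s$ be positive real numbers and $(\beta_i)_{i\in I}$ real
numbers. For $i\neq j$, put
$$E_{ij}=\sum_{v=1}^s w_v\log d_v(i,j)-\beta_i-\beta_j.$$
\begin{itemize}
\item[1)] If all the $E_{ij}$ are zero, then $M\leq 6s(s+3)$.
\item[2)] Suppose that all the $E_{ij}$ are nonnegative, and that $I$ is the
disjoint union of two sets $I_1,I_2$ of equal size with $E_{ij}=0$ for
$i\in I_1$, $j\in I_2$. Then $M\leq 12s(s+3)$.
\end{itemize}
\end{proposition}

In the next two sections we fix a single distance $d$. We put $\eps=0$ if it
is ultrametric and $\eps=1$ if it is archimedean.

\section{Normalization of a distance}

\begin{lemma}\label{L:balance}
There exist positive real numbers $m_i$ and unit vectors $x_i\in\R^3$ with
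$\sum_i x_i=0$, such that $\delta(i,j)=d(i,j)/(m_im_j)$ has the following
properties.
\begin{itemize}
\item[1)] If $\eps=0$, then $\delta$ is ultrametric, $\delta\leq 1$, and
$\delta(i,j)<1$ implies $x_i=x_j$.
\item[2)] If $\eps=1$, then $\delta(i,j)=\frac12|x_i-x_j|$.
\end{itemize}
\end{lemma}

\begin{proof}
1) Put $d(i,i)=0$. Among the closed balls with more than $M/2$ elements,
choose one of smallest radius, and let $o$ be its centre. The radius is
positive. After multiplying $d$ by a constant, we may assume that it is $1$.
Put $m_i=\max(1,d(i,o))$. Since $d(i,j)\leq\max(m_i,m_j)$, we have
$\delta\leq1$.

The ultrametric inequality for $\delta$ reads
$$d(i,k)\,m_j\leq\max\bigl(d(i,j)\,m_k,\ d(j,k)\,m_i\bigr).$$
By symmetry, assume $m_i\geq m_k$. If $m_j\leq m_k$, it follows from the
inequality for $d$. If $m_j>m_k$, then $d(j,k)=m_j$, and it follows from
$d(i,k)\leq m_i$.

Hence ``$i=j$ or $\delta(i,j)<1$'' is an equivalence relation. If $i$ lies in
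the chosen ball and $j$ does not, then $\delta(i,j)=1$. So each class lies in
the ball or in its complement. The complement has fewer than $M/2$ elements.
A class inside the ball has $d$-diameter less than $1$, so it has at most
$M/2$ elements, by minimality of the radius.

As long as there are at least four classes, merge the two smallest; their
union has at most $M/2$ elements. We end with three parts, one of them
possibly empty, of sizes $n_1,n_2,n_3\leq M/2$. These numbers are the sides of
a possibly degenerate triangle. So there are unit vectors $u_1,u_2,u_3$ with
$\sum n_ku_k=0$. Take $x_i=u_k$ for $i$ in the $k$-th part.

\smallskip
2) Consider the function $\Phi(g)=\sum_i\log|g\xi_i|$ on $\SL_2(\C)$, where
$|\cdot|$ is the hermitian norm. Since the $\xi_i$ span $\C^2$, the largest
term is at least $\log\|g\|-O(1)$. There are at least two other terms, and
their sum is bounded below because $|g\xi_i|\,|g\xi_j|\geq d(i,j)$. So $\Phi$
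attains its minimum at some $g$.

Put $m_i=|g\xi_i|$ and $\eta_i=g\xi_i/m_i$, and let $\Pi_i$ be the orthogonal
projection onto $\C\eta_i$. Identify $\R^3$ with the space of hermitian
$2\times2$ matrices of trace zero, with scalar product $\frac12\Tr(XY)$. Then
$x_i=2\Pi_i-1$ is a unit vector. For every $X$ in this space, the derivative
of $t\mapsto\Phi(e^{tX}g)$ at $0$ is
$\sum_i\Tr(X\Pi_i)=\sum_i\langle X,x_i\rangle$. It vanishes, so
$\sum_i x_i=0$. Finally $\delta(i,j)=|\det(\eta_i,\eta_j)|$, whence
$$\langle x_i,x_j\rangle=2|\langle\eta_i,\eta_j\rangle|^2-1=1-2\delta(i,j)^2.$$
This gives $|x_i-x_j|=2\delta(i,j)$.
\end{proof}

\section{The matrix attached to a distance}

Keep the notation of Lemma~\ref{L:balance}, and let
$\rho_i=\min_{j\neq i}\delta(i,j)$. Define a symmetric matrix $G$ by
\begin{equation}\label{eq:G}
G_{ij}=-\log\delta(i,j)\quad(i\neq j),\qquad
G_{ii}=-\log\rho_i+\tfrac43\eps.
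\end{equation}
In both cases $\delta\leq1$, so all the entries of $G$ are nonnegative.

\subsection{Positivity}

\begin{lemma}\label{L:pos}
If $(y_i)_{i\in I}$ are vectors of a Euclidean space with $\sum_i y_i=0$, then
$$\sum_{i,j}G_{ij}\langle y_i,y_j\rangle\geq0.$$
\end{lemma}

\begin{proof}
Suppose $\eps=0$. For $t>0$, the closed $\delta$-balls of radius $t$ partition
$I$. Let $\Psi_t(i,j)=1$ if $i$ and $j$ lie in the same ball and this ball has
at least two elements, and let $\Psi_t(i,j)=0$ otherwise. The matrix $\Psi_t$
is positive semidefinite, and $G=\int_0^1\Psi_t\,dt/t$.

Suppose $\eps=1$. Two balls of diameter $1$ in $\R^3$ whose centres are at
distance $u$ share a fraction $\psi(u)$ of their volume, where
$$\psi(u)=1-\tfrac32u+\tfrac12u^3\quad(0\leq u\leq1),\qquad
\psi(u)=0\quad(u\geq1).$$
Put $\delta(i,i)=0$. The matrix $\bigl(\psi(\delta(i,j)/t)\bigr)$ is a
positive multiple of the Gram matrix of the indicator functions of the balls
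of diameter $t$ centred at the points $x_i/2$. Replace its $i$-th row and
column by zero whenever $\rho_i\geq t$. This changes only diagonal entries,
and the resulting matrix $\Psi_t$ is still positive semidefinite. For $R>1$
and $i\neq j$, we have
\begin{align*}
\int_0^R\Psi_t(i,j)\,\frac{dt}{t}
&=\int_{\delta(i,j)/R}^1\psi(u)\,\frac{du}{u}
=G_{ij}+\log R-\tfrac43+O(1/R),\\
\int_0^R\Psi_t(i,i)\,\frac{dt}{t}&=\log R-\log\rho_i=G_{ii}+\log R-\tfrac43.
\end{align*}
The constant $\log R-\frac43$ contributes nothing to the sum in the statement,
since $\sum_i y_i=0$. It remains to let $R$ tend to infinity.
\end{proof}

\subsection{The sum of the entries}

\begin{lemma}\label{L:sum}
Put $Q=\sum_{i,j}G_{ij}\langle x_i,x_j\rangle$. Then
$$\sum_{i,j}G_{ij}\leq 4Q\qquad\text{and}\qquad
\eps M^2\leq\frac{6}{\log2}\,Q.$$
\end{lemma}

\begin{proof}
If $\eps=0$, then $x_i=x_j$ whenever $G_{ij}\neq0$. So
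$Q=\sum_{i,j}G_{ij}\geq0$, and both inequalities hold.

Suppose $\eps=1$. Put $t_{ij}=\langle x_i,x_j\rangle$ and
$L_{ij}=2G_{ij}-\log2$. Since $\sum_{i,j}t_{ij}=0$, we have
$2Q=\sum_{i,j}L_{ij}t_{ij}$. We claim that, for all $i,j$,
\begin{equation}\label{eq:L}
L_{ij}t_{ij}\geq t_{ij}^2\log2\qquad\text{and}\qquad
L_{ij}\leq t_{ij}+L_{ij}t_{ij}.
\end{equation}
For $i=j$ this holds because $t_{ii}=1$ and $L_{ii}\geq\frac83-\log2$. For
$i\neq j$ we have $L_{ij}=-\log(1-t_{ij})$ with $-1\leq t_{ij}<1$. By
convexity, the function $-\log(1-t)/t$ is increasing, and its value at $-1$ is
$\log2$. This gives the first inequality. The second is $-y\log y\leq1-y$ with
$y=1-t_{ij}$.

The symmetric $3\times3$ matrix $\sum_i x_ix_i^{\mathsf T}$ has trace $M$, and
the trace of its square is $\sum_{i,j}t_{ij}^2$. Hence
$\sum_{i,j}t_{ij}^2\geq M^2/3$, and the first inequality of \eqref{eq:L} gives
$Q\geq M^2(\log2)/6$. The second gives $\sum_{i,j}L_{ij}\leq2Q$. Therefore
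\[
\sum_{i,j}G_{ij}=\frac{\log2}{2}M^2+\frac12\sum_{i,j}L_{ij}\leq3Q+Q.\qedhere
\]
\end{proof}

\subsection{The diagonal entries}
Put $c=\frac43+\log2$.

\begin{lemma}\label{L:match}
There is a map $\sigma:I\to I$ without fixed points, whose fibres have at most
two elements, such that $G_{ii}\leq G_{i\sigma(i)}+c\,\eps$ for every $i$.
\end{lemma}

\begin{proof}
For each $i$, choose $\nu(i)\neq i$ with $\delta(i,\nu(i))=\rho_i$. For each
$j$ in the image of $\nu$, list the elements $i_1,\dots,i_k$ of $\nu^{-1}(j)$
by nondecreasing distance from $j$. Put $\sigma(i_1)=j$, and
$\sigma(i_l)=i_{l-1}$ for $l\geq2$.

An element $j$ has at most two preimages under $\sigma$: the first term of the
list $\nu^{-1}(j)$, and the successor of $j$ in the list to which $j$ belongs.
For $l\geq2$, both $i_l$ and $i_{l-1}$ are within distance $\rho_{i_l}$ of
$j$. Hence $\delta(i,\sigma(i))\leq2^{\eps}\rho_i$ for every $i$, and the
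result follows from \eqref{eq:G}.
\end{proof}

\section{Proof of Proposition \ref{P:main}}

Put $\kappa=1$ in case 1) and $\kappa=2$ in case 2). We may assume that
$M\geq s+2$.

For each $v$, denote by $\eps_v$, $m_i^v$, $x_i^v$, $G^v$, $Q_v$ and
$\sigma_v$ the objects attached above to $d_v$. Put
$$H=\sum_v w_vG^v,\qquad W=\sum_v w_v\eps_v,\qquad
b_i=\sum_v w_v\log m_i^v-\beta_i.$$
By hypothesis $W>0$. For $i\neq j$, we have
\begin{equation}\label{eq:H}
0\leq H_{ij}=b_i+b_j-E_{ij}\leq b_i+b_j.
\end{equation}
Put also
$$B=\sum_i b_i,\qquad E=\sum_{i\neq j}E_{ij},\qquad T=\Tr H-2B.$$
Summing \eqref{eq:H} shows that $B\geq0$.

\subsection{Lower bounds for $T$}
Let $(y_i)$ be unit vectors with sum zero. Then
$\sum_{i,j}(b_i+b_j)\langle y_i,y_j\rangle=0$, so that
\begin{equation}\label{eq:test}
\sum_v w_v\sum_{i,j}G^v_{ij}\langle y_i,y_j\rangle
=T-\sum_{i\neq j}E_{ij}\langle y_i,y_j\rangle.
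\end{equation}
By Lemma~\ref{L:pos}, each of the $s$ terms on the left is nonnegative.

In case 1), any such family, for example $(x_i^1)$, gives $T\geq0=E$. In case
2), take $y_i=1$ on $I_1$ and $y_i=-1$ on $I_2$; this gives $T\geq E$. In both
cases, the right side of \eqref{eq:test} is therefore at most $\kappa T$ for
every family $(y_i)$. Taking $y_i=x_i^v$ and keeping only the term of index
$v$, we find
$$w_vQ_v\leq\kappa T\qquad(1\leq v\leq s).$$
By \eqref{eq:H}, the sum of all the entries of $H$ is $2MB+T-E\geq2MB$.
Multiply the inequalities of Lemma~\ref{L:sum} by $w_v$ and sum over $v$. This
gives
\begin{equation}\label{eq:lower}
2MB\leq4\kappa sT\qquad\text{and}\qquad WM^2\leq\frac{6}{\log2}\,\kappa sT.
\end{equation}
In particular $T>0$.

\subsection{An upper bound for $T$}
By \eqref{eq:H}, at most one of the $b_i$ is negative. If $b_k<0$, all the
others are at least $|b_k|$, so $B\geq(M-2)|b_k|$. In every case, then,
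$$\sum_i\max(b_i,0)\leq B+\frac{B}{M-2}\leq B+\frac Bs.$$
The entries of all the $G^v$ are nonnegative, so
$w_vG^v_{ij}\leq H_{ij}\leq b_i+b_j$ for $i\neq j$. Lemma~\ref{L:match} now
gives
$$w_v\Tr G^v\leq\sum_i\bigl(b_i+b_{\sigma_v(i)}\bigr)+c\,w_v\eps_vM
\leq3B+\frac{2B}{s}+c\,w_v\eps_vM.$$
Summing over $v$ and subtracting $2B$, we obtain
\begin{equation}\label{eq:upper}
T\leq3sB+cWM.
\end{equation}

Together, \eqref{eq:lower} and \eqref{eq:upper} give
$$T\leq\frac{\kappa T}{M}\Bigl(6s^2+\frac{6c}{\log2}\,s\Bigr).$$
Since $T>0$ and $6c/\log2=6+8/\log2<18$, it follows that
$M\leq6\kappa s(s+3)$. \qed

\bigskip
{\large\bf Part 3. Theorems \ref{T:rank}, \ref{T:two} and \ref{T:orbit}}

\medskip
The absolute values $\|\cdot\|_v$ of a number field are normalized so that the
product formula holds. Thus $\|x\|_\pp=\Norm(\pp)^{-v_\pp(x)}$ at a finite
place. At an archimedean place given by an embedding $\iota$, we have
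$\|x\|_v=|\iota x|$ or $|\iota x|^2$. On any finite subset of the field,
$\log\|a-a'\|_v$ is therefore a positive multiple of the logarithm of a
distance, which is archimedean if $v$ is.

\section{Proof of Theorem \ref{T:rank}}

It suffices to treat a finite set $A$ with at least three elements. We may
assume that $\Gamma$ is generated by the nonzero differences of $A$.

The $\Q$-algebra generated by $A$ and the inverses of these differences is
finitely generated, so it has a homomorphism to $\overline{\Q}$. This
homomorphism is injective on $A$, because the differences are units, and the
image of $\Gamma$ has rank at most $r$. We may thus assume that $F$ is a
number field.

Each place $v$ of $F$ defines a linear form $\ell_v=\log\|\cdot\|_v$ on the
real vector space $\Gamma\otimes\R$, which has dimension at most $r$. All but
finitely many of these forms are zero, and their sum is zero. Fix an
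archimedean place $v_0$. Then $-\ell_{v_0}$ lies in the convex cone generated
by the other forms. By Carath\'eodory's theorem for cones, there are places
$v_1,\dots,v_k$, with $0\leq k\leq r$, and positive numbers $w_1,\dots,w_k$
such that
$$\ell_{v_0}+w_1\ell_{v_1}+\dots+w_k\ell_{v_k}=0.$$
Evaluate this relation at the differences $a-a'$. The hypotheses of
Proposition~\ref{P:main}, 1) are then satisfied, with $I=A$, $\beta=0$ and
$s=k+1\leq r+1$. The theorem follows.

\section{Proof of Corollary \ref{C:L}}

A maximal sphere packing has density at least $2^{-n}$, so
$\sigma_n\geq2^{-n}$. We also have $\Gamma(1+x)\geq(x/e)^x$ for $x>0$. The two
quantities in \eqref{eq:alpha} are therefore at least $e^{-n}$ and
$(2\pi e)^{-n/2}$. Since $e^2<2\pi e<18$, we get $\alpha_K\geq18^{-n/2}$. By
Theorem~\ref{T:M}, condition \textbf{(L)} implies
$$|D_K|<36\,n^2(n+3)^2\,18^n.$$
On the other hand, it is known unconditionally that
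$|D_K|^{1/n}\geq4\pi e^{\gamma}-o(1)$ as $n\to\infty$, where $\gamma$ is
Euler's constant (\cite{Od}). As $4\pi e^\gamma>22$, the degree $n$ is
bounded. Then $|D_K|$ is bounded as well, and Hermite's theorem completes the
proof.

\section{Proof of Theorem \ref{T:two}}

The sets $A$ and $B$ are disjoint. Let $I_1\subseteq A$ and $I_2\subseteq B$
be finite subsets of the same size $N\geq2$, and let $I=I_1\cup I_2$. For
distinct $x,y\in I$, put
$$E_{xy}=\sum_{v\in S}\log\|x-y\|_v=-\sum_{v\notin S}\log\|x-y\|_v.$$
If $x\in I_1$ and $y\in I_2$, then $E_{xy}=0$. If $x$ and $y$ lie in the same
part, then $x-y$ is a difference of two $S$-units, so it lies in $O_S$ and
$E_{xy}\geq0$. Proposition~\ref{P:main}, 2) gives $2N\leq12s(s+3)$, as
required.

\section{Proof of Theorem \ref{T:orbit}}

We may assume $N\geq3$. Put $P_i=f^i(P)$ and $I=\{0,\dots,N-1\}$. The points
$P_i$, for $i\in I$, are distinct. Choose homogeneous coordinates
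$\xi_i\in K^2$ for $P_i$. Let $v_\pp(\xi_i)$ be the smaller of the valuations
of the two coordinates, and $\|\xi_i\|_v$ the larger of their absolute values.

\subsection{Reduction of the orbit}
As in \cite{Na}, \cite{MS} and \cite{Ca}, we use the fact that $f$ preserves
congruences. Let $\pp\notin S$ and $k\geq1$. Under hypothesis 1), $f$ induces
a self-map of $\PP^1(O_S/\pp^k)$. Under hypothesis 2), it induces a self-map
of $O_S/\pp^k$. In both cases the reduction of $P$ has a preperiod $a$ and an
exact period $e$, and $e$ divides $m$. For $i\neq j$, we have
\begin{equation}\label{eq:cong}
P_i\equiv P_j\pmod{\pp^k}\quad\Longleftrightarrow\quad
\min(i,j)\geq a\ \text{ and }\ e\mid i-j.
\end{equation}
Moreover, for distinct $i,j\in I$, the number of $k\geq1$ for which this
congruence holds is
\begin{equation}\label{eq:count}
v_\pp\bigl(\det(\xi_i,\xi_j)\bigr)-v_\pp(\xi_i)-v_\pp(\xi_j).
\end{equation}

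For $e\mid m$ and distinct $i,j\in I$, let $X_e(i,j)$ be the set of pairs
$(\pp,k)$ for which the period is $e$ and $P_i\equiv P_j\pmod{\pp^k}$. This
set is finite, by \eqref{eq:count}. Put
$$d_e(i,j)=\prod_{(\pp,k)\in X_e(i,j)}\Norm(\pp)^{-1}.$$

\begin{lemma}\label{L:ultra}
The function $d_e$ is an ultrametric distance on $I$.
\end{lemma}

\begin{proof}
By \eqref{eq:cong}, the set $X_e(i,j)$ is empty if $e\nmid i-j$. Otherwise it
consists of the pairs of period $e$ and preperiod at most $\min(i,j)$. For
fixed $e$, these sets are therefore totally ordered by inclusion.

Let $i,j,l\in I$ be distinct. Since congruence is transitive, $X_e(i,l)$
contains $X_e(i,j)\cap X_e(j,l)$. It thus contains one of these two sets,
which gives the ultrametric inequality.
\end{proof}

\subsection{End of the proof}
The product formula and \eqref{eq:count} give, for distinct $i,j\in I$,
$$\sum_{v\in S}\log\|\det(\xi_i,\xi_j)\|_v+\sum_{e\mid m}\log d_e(i,j)
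=\beta_i+\beta_j,\qquad
\beta_i=\sum_{\pp\notin S}v_\pp(\xi_i)\log\Norm(\pp).$$
The term of an archimedean place is a positive multiple of the logarithm of an
archimedean distance. At a finite place $v\in S$, replace
$\|\det(\xi_i,\xi_j)\|_v$ by the chordal distance
$$\frac{\|\det(\xi_i,\xi_j)\|_v}{\|\xi_i\|_v\,\|\xi_j\|_v},$$
which is ultrametric. This only modifies the $\beta_i$. By
Lemma~\ref{L:ultra}, we can apply Proposition~\ref{P:main}, 1) with
$s+\tau(m)$ distances. This proves the first assertion of the theorem.

Finally, $m\leq N$ and $\tau(m)=O(m^{1/3})$, so
$\sqrt N\leq\sqrt6\,s+O(N^{1/3})$. This first gives $N=O(s^2)$, then
$\sqrt N\leq\sqrt6\,s+O(s^{2/3})$, and the second assertion follows.

\end{document}
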